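# Reversible diffusions, Liouville's theorem, and the Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Entire convex solutions of $\det D^2u=\mu$ in $\mathbf R^n$ have been classified for constant and periodic $\mu$, and for decaying perturbations of these. We treat every measure that is equidistributed at large scales. Modulo affine functions, the solutions form a space homeomorphic to $\mathbf R^{n(n+1)/2-1}$. If the equidistribution has a power rate, each solution is asymptotic to a quadratic form of determinant one, and each such form occurs exactly once. In particular, we classify the cyclically monotone allocations of Lebesgue measure to a Poisson process in every dimension $n\ge2$.

The main tool is a Liouville theorem that requires no ellipticity: two asymptotically quadratic convex functions with the same Monge–Ampère measure, whose difference is $O(|x|^{2-\varepsilon})$, differ by an affine function.

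## 1 Introduction

By the theorem of Jörgens, Calabi and Pogorelov ([J], [Ca], [P]), an entire convex solution of $\det D^2u=1$ is a quadratic polynomial. Caffarelli and Li extended the classification to compactly supported perturbations of the right side [CL1] and to positive periodic Hölder data [CL2]. Asymptotically periodic data were treated in [TZ], bounded periodic data in [LL], and arbitrary periodic measures in [JLTT]. The periodic arguments rest on the fact that a translate of a solution by a period is again a solution. Without such a symmetry, Chou and Wang [CW] obtained infinitely many entire solutions for data lying between two positive constants. To our knowledge, the problem of classifying the solutions has remained open for almost periodic data and for random data.

The random case is a question about optimal matching. If $\mu$ counts the points of a Poisson process, entire solutions correspond to locally optimal ways of allocating unit volume to each point. Huesmann and Sturm [HS] proved that there is a unique optimal *equivariant* allocation when the mean cost is finite, which for the quadratic cost means $n\ge3$. In the plane, Goldman, Huesmann and Otto [GHO] obtained a locally optimal allocation as a subsequential limit of recentred finite ones. Their compactness argument does not show that the limit is unique.

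This paper solves the classification problem for all equidistributed measures, a class that includes both examples. Theorem 4.2 identifies the space of solutions. Theorem 4.3 parametrizes it by asymptotic quadratic forms when there is a power rate. Corollary 4.7 lists all locally optimal Poisson allocations, and shows that the finite ones converge almost surely up to translation. We assume no regularity, positivity, doubling property or stationarity of $\mu$.

The method comes from Dubejko's work on circle packings [D] (see also [He], [HZ]). He joins two solutions by a path of solutions with linearly interpolated boundary values. The velocity of the path is harmonic for a reversible random walk, and rigidity follows from a Liouville property that survives arbitrary degeneration of the conductances. We use the same path. When $\mu$ is atomic, the corresponding walk moves between adjacent cells of a Laguerre tessellation, with conductance equal to the area of the common facet divided by the distance between the two atoms. These conductances have no lower bound. Dubejko obtains his Liouville property from recurrence, which fails for $n\ge3$ and does not control growing functions when $n=2$. Lemma 3.4 takes its place and leads to Theorem 3.1, on which all our uniqueness statements depend. Convergence theorems for walks of this kind appear in [GJN] and [BG].

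Several other tools are borrowed. The contact-set argument in Lemma 3.4 builds on Caffarelli and Gutiérrez [CG], and it uses the relaxed limits of [BP]. The iterations over scales follow [AL], [C] and [CL1]. Existence by a topological argument is in the spirit of [CW], and the comparison of three consecutive scales is a device of Simon [S].

## 2 Basic Facts

Throughout, $n\ge2$, $B_r$ is the open ball of radius $r$ about $0$, and $q(x)=|x|^2/2$. Lebesgue measure is written $|F|$ or $dx$. The letter $\ell$ stands for an affine function, and $C,c$ for positive constants depending only on $n$.

The *Monge–Ampère measure* of a convex function $u$ is $Mu(F)=|\partial u(F)|$. An *entire solution* for a locally finite measure $\mu$ is a convex function $u:\mathbf R^n\to\mathbf R$ with $Mu=\mu$. We write $\mathcal M(\mu)$ for the set of entire solutions modulo affine functions, with the topology of locally uniform convergence modulo affine functions.

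The next two statements are classical; see [G] and [F].

**Fact 2.1.** *Let $u,v$ be convex on a convex domain $\Omega$.*

1. *If $G\Subset\Omega$ is open, $u<v$ in $G$ and $u=v$ on $\partial G$, then $Mv(G)\le Mu(G)$.*
2. *If $\Omega$ is bounded, $u,v\in C(\overline\Omega)$, $Mu\ge Mv$, and $u\le v$ on $\partial\Omega$, then $u\le v$.*
3. *If $\Omega\subset B_1$, $u\in C(\overline\Omega)$ and $u=0$ on $\partial\Omega$, then $|u(x)|^n\le C\operatorname{dist}(x,\partial\Omega)\,Mu(\Omega)$.*
4. *If $u_j\to u$ locally uniformly, then $Mu_j\to Mu$ vaguely.*
5. *The vectors that are subgradients of $u$ at two distinct points form a null set.*

**Theorem 2.2.** *Let $\Omega$ be a bounded convex domain, $\sigma$ a finite measure on $\Omega$, and $g\in C(\partial\Omega)$. Assume that $\Omega$ is a ball or that $g$ is constant.*

1. *There is a unique convex $u\in C(\overline\Omega)$ with $Mu=\sigma$ and boundary values $g$. If $\sigma_k\to\sigma$ vaguely with bounded masses and $g_k\to g$ uniformly, the solutions converge locally uniformly.*
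2. *([CNS]) If $\Omega$ is a ball, $g$ is smooth, and $\sigma$ has a smooth positive density on $\overline\Omega$, then $u$ is smooth and $D^2u>0$ on $\overline\Omega$.*
3. *(Pogorelov, Calabi) If $\Omega\subset B_1$ contains a ball of radius $a$, $\sigma=dx$ and $g$ is constant, then $u$ is smooth. At distance at least $a$ from $\partial\Omega$, both $(D^2u)^{-1}$ and $D^ku$, $k\ge1$, are bounded in terms of $n,a,k$.*

Let $\mathcal P$ be the set of positive definite symmetric matrices of determinant one, and put $Q_A(x)=\frac12Ax\cdot x$. Let $d(A,A')$ be the least $s$ with $e^{-s}A\le A'\le e^sA$. This is a complete metric on $\mathcal P$, invariant under unimodular changes of variables. Since the logarithm is operator monotone,
$$\|\log A-\log A'\|\le d(A,A').\tag{2.1}$$
The logarithm identifies $\mathcal P$ with the space of traceless symmetric matrices, of dimension $n(n+1)/2-1$.

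All ellipsoids are open and centred at $0$. The ellipsoid $E=\{Ax\cdot x<r^2\}$, $A\in\mathcal P$, has *shape* $A$ and inradius $R=r\|A\|^{-1/2}$; we denote it by $E(A,R)$. The *excess* of $u$ on $E$ is
$$\operatorname{ex}(u,E)=r^{-2}\inf_\ell\sup_E|u-Q_A-\ell|.$$
To *normalize* $E$ is to substitute $x=rA^{-1/2}y$, divide functions by $r^2$, and divide measures by $r^n$. This turns $E$ into $B_1$, and it preserves excesses and the equation $Mu=\mu$.

The definitions give $E(A',R)\subset E(A,e^{d(A,A')}R)$. If $E(A',R')\subset E(A,R)$ and $d(A,A')\le1$, they also give
$$\operatorname{ex}(u,E(A',R'))\le C(R/R')^2\operatorname{ex}(u,E(A,R))+C\,d(A,A').\tag{2.2}$$
Finally, for $x\in E$,
$$|u(x)+u(-x)-2u(0)-Ax\cdot x|\le4r^2\operatorname{ex}(u,E).\tag{2.3}$$
Suppose the excess on $E(A,R)$ is small. By (2.3), a bound on $u$ in $B_R$ confines $A$ to a compact subset of $\mathcal P$. Conversely, a bound on $A$ bounds $u$ in $B_R$, once a supporting function at $0$ has been subtracted.

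**Lemma 2.3.** *If $u$ has excess at most $\delta\le c$ on both $E(A,R)$ and $E(A',R)$, then $d(A,A')\le C\delta$.*

*Proof.* Let $r\ge r'$ be the parameters of the two ellipsoids. By (2.3), $|Ax\cdot x-A'x\cdot x|\le8\delta r^2$ on the closure of their intersection. Taking $|x|=R$ with $Ax\cdot x=r^2$ gives $r'^2\ge(1-8\delta)r^2$. On the boundary of the intersection one of the two forms is at least $r'^2$, so their ratio there is $1+O(\delta)$. By homogeneity this holds everywhere. ∎

## 3 Variations of convex solutions

In this section we show that the difference of two nearly quadratic solutions is nearly harmonic. The error is small relative to the difference itself, however small that may be. Let $Pw$ denote the harmonic function in $B_{1/2}$ that agrees with $w$ on $\partial B_{1/2}$.

**Theorem 3.1.** *For every $\eta>0$ there is $\kappa=\kappa(n,\eta)>0$ with the following property. Let $u,v$ be convex on $B_1$, with $Mu=Mv$ and with excess at most $\kappa$ on $B_1$. Put $w=u-v$ and $X=\inf_\ell\sup_{B_1}|w-\ell|$. Then $|w-Pw|\le\eta X$ in $B_{1/2}$.*

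We give its consequences before the proof. Taylor's formula for $Pw$ shows that, on $B_{1/4}$,
$$w=\ell+\tfrac12Sx\cdot x+O\big((|x|^3+\eta)X\big),\qquad\operatorname{tr}S=0,\quad\|S\|\le CX.\tag{3.1}$$

**Corollary 3.2 (Liouville's theorem).** *Let $u,v$ be convex on $\mathbf R^n$ with $Mu=Mv$. If $u=Q_A+o(|x|^2)$ for some $A\in\mathcal P$, and $u-v=O(|x|^{2-\varepsilon})$ for some $\varepsilon>0$, then $u-v$ is affine.*

*Proof.* We may assume $A=I$. Let $X(r)=\inf_\ell\sup_{B_r}|u-v-\ell|$. Fix a small $t>0$ and apply (3.1) with $\eta=t^2$. For all large $r$ we get
$$X(tr)\le Ct^2X(r)\le t^{2-\varepsilon/2}X(r).$$
Hence $X(r)\le t^{k(2-\varepsilon/2)}X(t^{-k}r)$, which tends to $0$ as $k\to\infty$. ∎

The proof of Theorem 3.1 requires a definition and a lemma.

**Definition 3.3.** Let $\varphi$ be smooth with $D^2\varphi>0$. A $C^2$ function $h$ is *$\varphi$-harmonic* if $\operatorname{tr}\big((D^2\varphi)^{-1}D^2h\big)=0$.

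An equivalent equation is $\operatorname{div}(\operatorname{cof}D^2\varphi\,\nabla h)=0$. Thus $h$ is harmonic for the diffusion with conductance matrix $\operatorname{cof}D^2\varphi$ and reversible measure $M\varphi$. The lemma places no restriction on how these degenerate.

**Lemma 3.4.** *Let $D=B_{3/4}$. Let $\varphi_j$ be smooth on $\overline D$, with $D^2\varphi_j>0$ and $\varphi_j\to q$ uniformly. Let $h_j$ be $\varphi_j$-harmonic on $\overline D$, with $|h_j|\le1$. Then a subsequence of $h_j$ converges locally uniformly in $D$ to a harmonic function.*

*Proof.* Put $\mu_j=M\varphi_j$, so that $\mu_j\to dx$ vaguely. For $\varepsilon\in\{1,\frac12,\frac13,\dots\}$, let $\Gamma_j^\pm$ be the convex envelope on $\overline D$ of $z_j^\pm=\varphi_j\pm\varepsilon h_j$. Let $K_j^\pm\subset D$ be the set where $\Gamma_j^\pm=z_j^\pm$.

On $K_j^\pm$ we have $D^2z_j^\pm\ge0$ and $\operatorname{tr}((D^2\varphi_j)^{-1}D^2z_j^\pm)=n$. The arithmetic–geometric mean inequality gives $\det D^2z_j^\pm\le\det D^2\varphi_j$ there. A supporting plane of $\Gamma_j^\pm$ at a point outside $K_j^\pm$ touches the graph along a segment. Fact 2.1(5) and the area formula therefore yield
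$$M\Gamma_j^\pm(F)\le\mu_j(F\cap K_j^\pm)\qquad\text{for Borel }F\subset D.\tag{3.2}$$

Pass to a subsequence along which $\Gamma_j^\pm\to\Gamma^\pm$ locally uniformly for every $\varepsilon$. For $x\in\overline D$ set
$$h_*(x)=\liminf_{j\to\infty,\ y\to x}h_j(y),\qquad h^*(x)=\limsup_{j\to\infty,\ y\to x}h_j(y).$$
In $D$ we then have
$$M\Gamma^\pm\le dx,\qquad|\Gamma^\pm-q|\le\varepsilon,\qquad\Gamma^+\le q+\varepsilon h_*,\qquad\Gamma^-\le q-\varepsilon h^*.\tag{3.3}$$

We first show that $h_*$ is superharmonic. Let a smooth function $\psi$ touch $h_*$ from below at $x_0\in D$. After blending $\psi$ with the constant $-1$ away from $x_0$, we may assume $\psi\le h_*$ on $\overline D$. Then $h_j\ge\psi-o(1)$ uniformly. For small $\varepsilon$ the function $q+\varepsilon\psi$ is convex, so $q+\varepsilon\psi\le\Gamma^+$. By (3.3), equality holds at $x_0$.

Suppose $\det(I+\varepsilon D^2\psi(x_0))>1$. Choose $a>0$ small, and then $b>0$ small. Near $x_0$ the function $\tilde\psi=q+\varepsilon\psi-a|x-x_0|^2+b$ is convex, with Hessian determinant greater than $1$. The set $G=\{\Gamma^+<\tilde\psi\}$ is a small neighbourhood of $x_0$. Fact 2.1(1) gives
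$$|G|<M\tilde\psi(G)\le M\Gamma^+(G)\le|G|,$$
which is absurd. Letting $\varepsilon\to0$, we conclude that $\Delta\psi(x_0)\le0$. So $h_*$ is superharmonic, and by symmetry $h^*$ is subharmonic.

Next we show that $h_*=h^*$ almost everywhere. Fix a ball $D'\Subset D$ and $\gamma>0$. By (3.3) and Fact 2.1(4), we can fix $\varepsilon$ so that $M\Gamma^\pm(D')>|D'|-\gamma$. For large $j$, (3.2) gives $\mu_j(D'\cap K_j^\pm)>|D'|-\gamma$, while $\mu_j(D')<|D'|+\gamma$. Hence
$$\mu_j(D'\cap K_j^+\cap K_j^-)>|D'|-3\gamma.$$
On this intersection $\Gamma_j^++\Gamma_j^-=2\varphi_j$. For large $j$ it therefore lies in any prescribed neighbourhood of the compact set
$$Z=\{x\in\overline{D'}:\Gamma^++\Gamma^-=2q\}.$$
It follows that $|Z|\ge|D'|-3\gamma$. On $Z$, adding the last two inequalities of (3.3) gives $h^*\le h_*$. Since $\gamma$ and $D'$ are arbitrary, $h_*=h^*$ almost everywhere.

The mean value inequalities now give $h^*\le h_*$ at every point of $D$. So the two functions coincide and are harmonic, and the convergence is locally uniform. ∎

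*Proof of Theorem 3.1.* Lemma 3.4, applied to a sequence of putative counterexamples, provides $\kappa>0$ such that
$$|h-Ph|\le\eta\sup_D|h|\quad\text{in }B_{1/2}\tag{3.4}$$
whenever $h$ is $\varphi$-harmonic on $\overline D$ and $|\varphi-q|\le4\kappa$ there.

Subtract affine functions so that $|u-q|\le\kappa$ and $\sup_{B_1}|u-v|=X\le2\kappa$. Let $B=B_{7/8}$. Let $f_k$ be a sequence of mollifications of $Mu$, each increased by $1/k$. Let $g_k,g_k'$ be the corresponding mollifications of $u,v$, so that $|g_k-g_k'|\le X$ on $\partial B$. For $s\in[0,1]$ solve
$$\det D^2u_{k,s}=f_k\ \text{ in }B,\qquad u_{k,s}=sg_k+(1-s)g_k'\ \text{ on }\partial B.$$
By Theorem 2.2(2) and the implicit function theorem, these solutions are smooth on $\overline B$ and depend smoothly on $s$. By Theorem 2.2(1), $u_{k,1}\to u$ and $u_{k,0}\to v$ uniformly on $\overline D$.

Differentiating the equation in $s$ shows that the velocity $h_{k,s}=\partial_su_{k,s}$ is $u_{k,s}$-harmonic. Its boundary values are $g_k-g_k'$, so $|h_{k,s}|\le X$ by the maximum principle. In particular $|u_{k,s}-u_{k,1}|\le2\kappa$. Hence $|u_{k,s}-q|\le4\kappa$ on $\overline D$ for all $s$, once $k$ is large.

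Thus (3.4) applies along the whole path. Integrating it over $s$ gives
$$\big|(u_{k,1}-u_{k,0})-P(u_{k,1}-u_{k,0})\big|\le\eta X\quad\text{in }B_{1/2},$$
and we let $k\to\infty$. ∎

## 4 Classification of entire solutions

We now specify the measures under consideration.

**Definition 4.1.** For a locally finite measure $\mu$, let
$$\omega(\rho)=\sup\frac{\big|\mu(K)-|K|\big|}{|E|},$$
the supremum being over ellipsoids $E\supset B_\rho$ and convex Borel sets $K\subset E$. We call $\mu$ *equidistributed* if $\omega(\rho)\to0$ as $\rho\to\infty$. It has a *power rate* if $\omega(\rho)=O(\rho^{-\alpha})$ for some $\alpha>0$.

Any other positive mean density reduces to density one on multiplying $u$ by a constant.

Suppose $\mu(Q)/|Q|\to1$ uniformly over cubes $Q$ as the side length tends to infinity. Then $\mu$ is equidistributed, because the grid cubes of side $\sqrt\rho$ that meet $\partial K$ have total volume at most $C\rho^{-1/2}|E|$. This covers all nonnegative Bohr almost periodic densities of mean one. The same argument with period cells gives $\omega(\rho)=O(1/\rho)$ for the periodic measures of [CL2], [LL] and [JLTT].

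**Theorem 4.2.** *If $\mu$ is equidistributed, then $\mathcal M(\mu)$ is homeomorphic to $\mathcal P$, and hence to $\mathbf R^{n(n+1)/2-1}$.*

**Theorem 4.3.** *Suppose $\mu$ has a power rate. Then there is $\gamma>0$ such that the following hold.*

1. *For each $A\in\mathcal P$ there is an entire solution $u_A=Q_A+O(|x|^{2-\gamma})$.*
2. *Every entire solution equals $u_A+\ell$ for exactly one $A$.*
3. *If $Mu_j=\mu$ in $E(A,L_j)$, $L_j\to\infty$ and $\operatorname{ex}(u_j,E(A,L_j))\to0$, then $u_j\to u_A$ locally uniformly modulo affine functions.*

Three lemmas will supply the small excess needed in Theorem 3.1. Put $\beta=1/(3n(n+1))$.

**Lemma 4.4.** *Let $\sigma$ satisfy $|\sigma(K)-|K||\le\omega\le1$ for all convex Borel $K\subset B_1$. Let $Mu=\sigma$ and $Mp=dx$ in a convex domain $\Omega\subset B_1$, with $u$ and $p$ equal to the same constant on $\partial\Omega$. Then $|u-p|\le C\omega^\beta$.*

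*Proof.* Take the constant to be $0$ and extend $u,p$ by $0$. By Fact 2.1(3) and convexity along chords, both functions have $C^{1/n}$ norm at most $C$. So we may assume that $\omega$ is small and positive.

Set $s=\omega^{1/(n+1)}$ and $\eta=s^{1/(2n)}$. Half-open grid cubes $Q\subset B_1$ of side $s$ satisfy $|\sigma(Q)-|Q||\le s|Q|$. Let $z$ be either $(1+\eta)p-u$ or $u-(1-\eta)p$. Its oscillation on a cube is at most $\tau=Cs^{1/n}$.

For $a>0$ put $G(a)=\{z>a\}\Subset\Omega$. The cubes that meet $G(a+\tau)$ lie in $G(a)$. In the two cases, Fact 2.1(1) gives respectively
$$(1+\eta)^n|G(a+\tau)|\le\sigma(G(a+\tau))\le(1+s)|G(a)|,$$
$$(1-s)|G(a+\tau)|\le\sigma(G(a))\le(1-\eta)^n|G(a)|.$$
Either way $|G(a)|\ge(1+\eta)|G(a+\tau)|$.

If $\max z>(k+2)\tau$, then $G((k+1)\tau)$ contains a cube, and so $(1+\eta)^ks^n\le|B_1|$. Hence $\max z\le C\tau\eta^{-1}\log(1/s)$. Therefore $|u-p|\le C\eta\log(1/s)\le C\omega^\beta$. ∎

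**Lemma 4.5.** *There is $\theta=\theta(n)\in(0,\frac18)$ with the following property. Suppose $Mu=\mu$ in $E(A,R)$, $\operatorname{ex}(u,E(A,R))\le\delta\le c$, and $\omega(R)\le c$. Then some $A'\in\mathcal P$ satisfies*
$$d(A,A')\le C\delta,\qquad\operatorname{ex}(u,E(A',\theta R))\le\tfrac12\delta+C\omega(R)^\beta.$$

*Proof.* Normalize, and subtract an affine function so that $|u-q|\le\delta$ on $B_1$. The set $\Omega=\{u<\frac14\}$ lies between $B_{2/3}$ and $B_{3/4}$. Let $p$ solve $Mp=dx$ in $\Omega$ with boundary value $\frac14$. Then $|u-p|\le C\omega(R)^\beta$ by Lemma 4.4, and $|p-q|\le\delta$ by Fact 2.1(2).

By Theorem 2.2(3), $p-q$ solves a linear uniformly elliptic equation in $B_{3/5}$, with controlled smooth coefficients. Schauder estimates give $\|p-q\|_{C^3(B_{1/2})}\le C\delta$. Let $A'$ be the shape that equals $D^2p(0)$ in normalized coordinates. By Taylor's formula, the excess on $E(A',\theta R)$ is at most $C\theta\delta+C\theta^{-2}\omega(R)^\beta$. Fix $\theta$ with $C\theta\le\frac12$. ∎

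**Lemma 4.6.** *If $\mu$ is equidistributed and $u$ is an entire solution, then there are $A_j\in\mathcal P$ and $L_j\to\infty$ with $\operatorname{ex}(u,E(A_j,L_j))\to0$.*

*Proof.* The set $\partial u(\mathbf R^n)$ has positive measure. After subtracting an affine function we may therefore assume that $\min u=0$ and $u(x)\to\infty$ as $|x|\to\infty$.

The set $\{u<h\}$ contains a ball $B_L$, where $L\to\infty$ as $h\to\infty$. By John's lemma it lies in an ellipsoid $E$ of comparable volume. Normalize $E$. Then $\{u<h\}$ becomes a convex domain $\Omega\subset B_1$ containing a ball of radius $c$, and $u-h$ becomes a function $\tilde u$ vanishing on $\partial\Omega$.

Let $Mp=dx$ in $\Omega$, with $p=0$ on $\partial\Omega$. Then $|\tilde u-p|\le C\omega(L)^\beta$ by Lemma 4.4, and $\min p\le-c$ by comparison with a paraboloid. Also $\tilde u(0)-\min\tilde u\le u(0)/L^2$. So $p(0)\le-c/2$ for large $h$, and Fact 2.1(3) bounds $\operatorname{dist}(0,\partial\Omega)$ from below.

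Theorem 2.2(3) now applies near $0$. For small $t$, the excess of $\tilde u$ on $\{D^2p(0)y\cdot y<t^2\}$ is at most $Ct+Ct^{-2}\omega(L)^\beta$. In the original coordinates this ellipsoid contains $B_{ctL}$. Let $h\to\infty$, with $t\to0$ sufficiently slowly. ∎

*Proof of Theorem 4.2.* We use a small number $\delta=\delta(n)$, fixed in Step 3. Choose $\rho$ so large that the error terms $C\omega(\rho)^\beta$ from Lemmas 4.4 and 4.5 are at most $\delta/2$.

Suppose $Mu=\mu$ in $E(A,L)$, with excess at most $\delta$. We can iterate Lemma 4.5 down to inradius $\rho$, and the excess stays at most $\delta$. Hence for each $R\in[\rho,L/4]$ there is $A'$ with $E(A',4R)\subset E(A,L)$ and
$$\operatorname{ex}(u,E(A',4R))\le\theta^{-2}\delta,\qquad d(A,A')\le C\delta\log(L/R).\tag{4.1}$$
For an entire solution, Lemma 4.6 shows that the first inequality can be achieved for every $R\ge\rho$.

**Step 1: the map $\Phi$.** Fix a radial function $0\le\chi\in C_c^\infty(B_1)$ with integral one. Let $\chi_E$ be its linear transplant to an ellipsoid $E$, again with integral one. Define the averaged Hessian
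$$H(u,E)=\int u\,D^2\chi_E\,dx.$$
Say that $u$ is *adapted to $A$* if $H(u,E(A,\rho))$ is a scalar multiple of $A$. Call $A_0$ a *witness* for $u$ if $\operatorname{ex}(u,E(A_0,4\rho))\le\theta^{-2}\delta$.

Given a witness, normalize $E(A_0,\rho)$. Then $u=q+\ell+g$ with $|g|\le C\delta$ on $B_4$. For $d(A,A_0)\le\frac12$ we have, in these coordinates,
$$H(u,E(A,\rho))=I+\int g\,D^2\chi_{E(A,\rho)}.$$
The kernel is supported in $B_2$, bounded, and Lipschitz in $A$, with constants depending only on $n$. So $A\mapsto H/(\det H)^{1/n}$ maps the ball $\{d(A,A_0)\le\frac12\}$ into $\{d(A,A_0)\le C\delta\}$, with Lipschitz constant $C\delta$.

Its unique fixed point is the unique $A$ in that ball to which $u$ is adapted. Denote it by $\Phi(u)$. By Lemma 2.3 it does not depend on the witness, and by (2.2) the excess of $u$ on $E(\Phi(u),2\rho)$ is at most $C\delta$.

The map $\Phi$ is continuous under locally uniform convergence modulo affine functions. Indeed, the witnesses of a convergent sequence are bounded by (2.3). A limit of witnesses is a witness, and adaptedness passes to the limit.

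**Step 2: $\Phi:\mathcal M(\mu)\to\mathcal P$ is proper and onto.** Consider solutions $u_j$ on ellipsoids whose inradii tend to infinity, with excess at most $\delta$ and with $\Phi(u_j)$ bounded. Apply (4.1) with $R=2^k\rho$. By (2.2) and Lemma 2.3, the shapes obtained for consecutive $k$ are within $C\delta$ of each other. For fixed $k$ they are therefore bounded in $j$. By (2.3), a subsequence of $u_j$ converges modulo affine functions to an entire solution. In particular $\Phi$ is proper.

For $L\ge4\rho$, let $u_{L,A}$ solve $Mu=\mu$ in $E(A,L)$ with boundary values $Q_A$. Its excess is at most $\delta$ by Lemma 4.4. It depends continuously on $A$, by Theorem 2.2(1) in normalized coordinates. So $A\mapsto\Phi(u_{L,A})$ is continuous, and by (4.1) it moves points a bounded distance.

By (2.1), in logarithmic coordinates this map is a bounded continuous perturbation of the identity. Brouwer's theorem shows that it is onto. Given $A_*\in\mathcal P$, choose for each $L$ a solution with $\Phi(u_{L,A})=A_*$. A subsequential limit as $L\to\infty$ is an entire solution with $\Phi=A_*$.

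**Step 3: $\Phi$ is injective.** Let $t=t(n)$ be small. Take $\kappa\in(0,\frac14)$ so small that Theorem 3.1, with $\eta=t^6$, applies to functions of excess $C\kappa$. Set $\delta=\kappa t^3$.

Suppose $u,v$ are entire solutions with $\Phi(u)=\Phi(v)$, and that $w=u-v$ is not affine. Put $R_k=t^{-k}\rho$. Choose shapes $A_k,A_k'$, with $A_0=A_0'=\Phi(u)$, such that
$$\operatorname{ex}(u,E(A_k,2R_k))\le C\delta,\qquad\operatorname{ex}(v,E(A_k',2R_k))\le C\delta.$$
By (2.2) and Lemma 2.3, consecutive shapes in either sequence are within $Ct^{-2}\delta\le\kappa/2$ of each other. Let $m\ge1$ be the first index with $d(A_m,A_m')>\kappa$, and let $m=\infty$ if there is none. Define
$$F_k=E(A_k,R_k),\qquad X_k=\inf_\ell\sup_{F_k}|w-\ell|.$$
For $k\le m$ we have $d(A_k,A_k')\le2\kappa$, so both $u$ and $v$ have excess at most $C\kappa$ on $F_k$. Call a finite index $k$ *good* if $1\le k\le m$ and $X_{k-1}\ge t^{5/2}X_k>0$.

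We claim that a good index exists. If $m=\infty$, then $X_k=O((2/t)^{2k})$, and $X_k>0$ for large $k$. Since $t^{-5/2}>(2/t)^2$, some index is good.

If $m<\infty$, normalize $F_m$. Then $w=q-Q_{\tilde A}+\ell+O(\delta)$ on $B_1$, where $\kappa<d(\tilde A,I)\le2\kappa$. In these units $X_m\le C\kappa$ and $X_{m-1}\ge c\kappa t^2-C\delta$. So $m$ is good, and the claim is proved.

Let $k$ be the least good index. Normalize $F_k$, and multiply $w$ by a constant so that $X_k=1$. By (3.1),
$$w=\ell+\tfrac12Sx\cdot x+O(|x|^3+t^6)\quad\text{on }B_{1/4},\qquad\operatorname{tr}S=0.$$
For $i\in\{1,2\}$ with $i\le k$, the ellipsoid $F_{k-i}$ lies between $B_{t^i/2}$ and $B_{2t^i}$. Therefore
$$c\|S\|t^{2i}-Ct^{3i}\le X_{k-i}\le C\|S\|t^{2i}+Ct^{3i}.$$
As $k$ is good, this forces $\|S\|\ge ct^{1/2}$.

If $k\ge2$, it follows that $X_{k-2}\ge ct^2X_{k-1}\ge t^{5/2}X_{k-1}$. Then $k-1$ is good, contrary to the choice of $k$.

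If $k=1$, then $H(w,F_0)=S+O(t)$. Both $u$ and $v$ are adapted to $A_0$, so this matrix is a multiple of the shape of $F_0$. In the present coordinates that shape is within $\kappa$ of $I$. Taking traces shows that the multiple is $O(t)$. Hence $\|S\|\le Ct$, which again is a contradiction.

Thus $\Phi$ is a continuous proper bijection, and hence a homeomorphism. ∎

*Proof of Theorem 4.3.* Put $\gamma=\min(\alpha\beta,\frac12)$. Constants $C'$ may depend on $\mu$. Let $\rho$ be large. Suppose $Mu=\mu$ in $E(A,L)$, and that the excess $\varepsilon$ there is small.

Iterating Lemma 4.5 gives shapes $A_k$ at the inradii $R_k=\theta^kL\ge\rho$, with $A_0=A$. The corresponding excesses are at most $\delta_k$, where
$$\delta_0=\varepsilon,\qquad\delta_{k+1}=\tfrac12\delta_k+C'R_k^{-\gamma},\qquad d(A_k,A_{k+1})\le C\delta_k.$$
Summing geometric series gives $\sum_{i\le k}\delta_i\le2\varepsilon+C'R_k^{-\gamma}$. This bounds both $\delta_k$ and $d(A,A_k)$, so (2.2) yields
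$$\operatorname{ex}(u,E(A,R))\le C'(\varepsilon+R^{-\gamma})\qquad(\rho\le R\le L).\tag{4.2}$$

Let $u_j$ be as in (3). Such sequences exist, since the Dirichlet solutions $u_{L,A}$ have excess $O(L^{-\gamma})$ by Lemma 4.4. By (4.2) and (2.3), the $u_j$ are locally bounded modulo affine functions. Every limit $u$ is an entire solution satisfying
$$\operatorname{ex}(u,E(A,R))\le C'R^{-\gamma}\qquad(R\ge\rho).\tag{4.3}$$
Comparing the optimal affine functions at consecutive dyadic scales turns (4.3) into $u=Q_A+O(|x|^{2-\gamma})$. By Corollary 3.2, any two solutions with this property differ by an affine function. This proves (1) and (3).

For (2), take $A_j,L_j$ from Lemma 4.6. By (4.2) with $R=\rho$ and by (2.3), the $A_j$ stay in a compact set. If $A$ is a limit point, then (4.2) gives (4.3). Hence $u=u_A+\ell$, and $A$ is determined by the asymptotics of $u$. ∎

Let $\Pi$ be a Poisson process of intensity one in $\mathbf R^n$. An *allocation* assigns almost every point of $\mathbf R^n$ to a point of $\Pi$, in such a way that each point of $\Pi$ receives a cell of volume one. It is *cyclically monotone*, or locally optimal, if no permutation of finitely many assignments lowers the sum of squared distances. We identify allocations that agree almost everywhere.

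**Corollary 4.7.** *Let $n\ge2$. Almost surely, the following hold.*

1. *The counting measure $\mu$ of $\Pi$ has a power rate.*
2. *The cyclically monotone allocations are exactly those with cells $b+\partial u_A(x)$, $x\in\Pi$, where $A\in\mathcal P$ and $b\in\mathbf R^n$.*
3. *Transport Lebesgue measure on a centred cube of volume $\mu((-L,L)^n)$ optimally, for the quadratic cost, to $\Pi\cap(-L,L)^n$. Let $V_L(x)$ be the cell of $x$. There are vectors $b_L$ such that, for every $x\in\Pi$, $V_L(x)-b_L\to\partial u_I(x)$ in the Hausdorff metric as $L\to\infty$.*

*Proof.* (1) Let $E=T_0B_1\supset B_\rho$, with $\rho$ large. Round $2T_0$ to an integer matrix $T$. Then $E\subset T[-1,1)^n$, the integer $N=|\det T|$ is comparable to $|E|$, and $\|T\|\le CN$. For each $N$ there are at most $CN^{n^2}$ such matrices.

Divide $T[-1,1)^n$ into $m^n$ congruent parallelepipeds, where $m=\lceil N^{1/(4n)}\rceil$. Each has volume at least $N^{3/4}$. By Chernoff's bound, its number of points differs from its volume by a relative error above $N^{-1/4}$ with probability at most $2\exp(-cN^{1/4})$. By the Borel–Cantelli lemma, almost surely this happens for only finitely many $N$.

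A convex set $K\subset E$ lies between two unions of these parallelepipeds whose volumes differ by at most $CN/m$. Since $N\ge c\rho^n$, we obtain $\omega(\rho)=O(\rho^{-1/4})$.

(2) By Rockafellar's theorem [V], a cyclically monotone allocation is almost everywhere the gradient of a convex function. The Legendre transform $u$ of that function is finite on $\Pi$, and hence on its convex hull $\mathbf R^n$. It satisfies $Mu=\mu$, and the cells are the sets $\partial u(x)$. Theorem 4.3(2) now gives the stated form.

Conversely, $u_A$ grows superlinearly, so $\partial u_A(\mathbf R^n)=\mathbf R^n$. Since $Mu_A=\mu$, the sets $\partial u_A(x)$, $x\in\Pi$, are the cells of a cyclically monotone allocation, and so are their translates by $b$.

(3) By Brenier's theorem [V], $V_L(x)=\partial u_L(x)$ for a convex function $u_L$ with $Mu_L=\mu$ in $(-L,L)^n$. After scaling by $L$, both marginals converge to Lebesgue measure on $(-1,1)^n$. Stability of optimal transport then gives $L^{-2}u_L(L\,\cdot)\to q$ locally uniformly on that cube, modulo constants. Thus $\operatorname{ex}(u_L,B_{L/2})\to0$.

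By Theorem 4.3(3), $u_L-\ell_L\to u_I$ for suitable affine functions $\ell_L$. Put $b_L=\nabla\ell_L$. The sets $V_L(x)-b_L$ stay bounded, and each of their Hausdorff limits is a convex body of volume one contained in $\partial u_I(x)$. The latter also has volume one, so the two coincide. ∎

**Concluding Remarks.** (1) Theorem 4.3 fails under equidistribution alone. Let $A(s)$ be a smooth curve in a compact part of $\mathcal P$, with bounded derivatives. Take it constant for $s\le s_0$ and without a limit as $s\to\infty$. For large $s_0$, the function $u(x)=\frac12A(\log\log|x|)x\cdot x$, continued as a quadratic near $0$, is convex, and $\det D^2u\to1$ at infinity. Its Monge–Ampère measure is equidistributed, yet $u$ is asymptotic to no quadratic form. This is why the map $\Phi$ records the shape of a solution at one finite scale.

(2) For an almost periodic density without a rate, Theorem 4.2 determines the space of solutions. We have not decided whether each of them is asymptotic to a quadratic form.

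## References

[AL] M. Avellaneda and F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).

[BG] A. Bou-Rabee and E. Gwynne, *Random walk on sphere packings and Delaunay triangulations in arbitrary dimension*, arXiv preprint (2024).

[BP] G. Barles and B. Perthame, *Exit time problems in optimal control and vanishing viscosity method*, SIAM J. Control Optim. 26 (1988).

[C] L. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. 131 (1990).

[Ca] E. Calabi, *Improper affine hyperspheres of convex type and a generalization of a theorem by K. Jörgens*, Michigan Math. J. 5 (1958).

[CG] L. Caffarelli and C. Gutiérrez, *Properties of the solutions of the linearized Monge–Ampère equation*, Amer. J. Math. 119 (1997).

[CL1] L. Caffarelli and Y. Y. Li, *An extension to a theorem of Jörgens, Calabi, and Pogorelov*, Comm. Pure Appl. Math. 56 (2003).

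[CL2] L. Caffarelli and Y. Y. Li, *A Liouville theorem for solutions of the Monge–Ampère equation with periodic data*, Ann. Inst. H. Poincaré Anal. Non Linéaire 21 (2004).

[CNS] L. Caffarelli, L. Nirenberg and J. Spruck, *The Dirichlet problem for nonlinear second-order elliptic equations I*, Comm. Pure Appl. Math. 37 (1984).

[CW] K.-S. Chou and X.-J. Wang, *Entire solutions of the Monge–Ampère equation*, Comm. Pure Appl. Math. 49 (1996).

[D] T. Dubejko, *Recurrent random walks, Liouville's theorem, and circle packings*, arXiv:math/9505205.

[F] A. Figalli, *The Monge–Ampère Equation and Its Applications*, EMS, 2017.

[G] C. Gutiérrez, *The Monge–Ampère Equation*, 2nd ed., Birkhäuser, 2016.

[GHO] M. Goldman, M. Huesmann and F. Otto, *A large-scale regularity theory for the Monge–Ampère equation with rough data and application to the optimal matching problem*, arXiv preprint (2018).

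[GJN] O. Gurel-Gurevich, D. Jerison and A. Nachmias, *The Dirichlet problem for orthodiagonal maps*, Adv. Math. 374 (2020).

[He] Z.-X. He, *Rigidity of infinite disk patterns*, Ann. of Math. 149 (1999).

[HS] M. Huesmann and K.-T. Sturm, *Optimal transport from Lebesgue to Poisson*, Ann. Probab. 41 (2013).

[HZ] B. Hua and P. Zhou, *The rigidity of Doyle circle packings on the infinite hexagonal triangulation*, arXiv:2404.11258.

[J] K. Jörgens, *Über die Lösungen der Differentialgleichung $rt-s^2=1$*, Math. Ann. 127 (1954).

[JLTT] T. Jin, Y. Y. Li, H. V. Tran and X. Tu, *A Liouville theorem for convex functions with periodic Monge–Ampère measure*, arXiv preprint (2025).

[LL] Y. Y. Li and S. Lu, *Monge–Ampère equation with bounded periodic data*, Anal. Theory Appl. 38 (2022).

[P] A. V. Pogorelov, *On the improper convex affine hyperspheres*, Geom. Dedicata 1 (1972).

[S] L. Simon, *Isolated singularities of extrema of geometric variational problems*, Lecture Notes in Math. 1161, Springer, 1985.

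[TZ] E. Teixeira and L. Zhang, *Global Monge–Ampère equation with asymptotically periodic data*, Indiana Univ. Math. J. 65 (2016).

[V] C. Villani, *Topics in Optimal Transportation*, AMS, 2003.
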